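# The order of the boundary fluctuations of the random walk range conditioned on survival among Bernoulli obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A simple random walk on $\mathbb Z^d$, $d\ge2$, is killed by Bernoulli obstacles and conditioned to survive until time $N$ under the annealed law. Its range is known to be a ball of radius $\varrho_N\asymp N^{1/(d+2)}$ up to an error $\varrho_N^{\epsilon}$ with some $\epsilon<1$, and the true size of the error has been open. We determine it when the density of obstacles is sufficiently high: in every dimension $d\ge 2$, the distance from the range to the nearest ball is of order exactly $(\log N)^2$. The lower bound is a lattice effect. Near the poles of the ball the boundary forms flat terraces, and the steps between them pull it inward. We also show that the number of boundary sites is of order $\varrho_N^{d-1}$.

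*MSC.* Primary: 60K37; Secondary: 60K35, 35R35.

*Keywords.* Bernoulli obstacles, random walk range, annealed law, free boundary, interface rigidity.

## 1 Introduction

Fix $d\ge2$ and $p\in(0,1)$. Each site of $\mathbb Z^d$ is independently *open* with probability $p$ and carries an *obstacle* otherwise. We write $\mathcal O$ for the set of obstacles, and $\mathbb P$ and $\mathbb E$ for its law and expectation. A simple random walk $S$ with law $\mathbf P$ starts at the origin and dies at the first time $\tau_{\mathcal O}$ at which it lies in $\mathcal O$. We study the shape of the range $S_{[0,N]}=\{S_0,\dots,S_N\}$ under the *annealed law*
$$\mu_N=\mathbb P\otimes\mathbf P(\,\cdot\mid\tau_{\mathcal O}>N).$$
Equivalently, each path is weighted by $p^{|S_{[0,N]}|}$.

We begin with what is known. Put $\beta=\log(1/p)$. Let $B(x;r)$ be the Euclidean ball, and let $\lambda_*$ be the principal Dirichlet eigenvalue of $-\Delta$ in $B(0;1)$. Donsker and Varadhan [DV] showed that $-\log\mathbb P\otimes\mathbf P(\tau_{\mathcal O}>N)$ is asymptotic to
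$$\min_{r>0}\Big\{\beta\,\mathrm{vol}(B(0;r))+\frac{N\lambda_*}{2dr^2}\Big\}.$$
We denote the minimizer by $\varrho_N$. That the range really is a ball of this radius was established by Sznitman [Sz] and Povel [P] (confinement for the Brownian analogue), Bolthausen [B] ($d=2$), and Berestycki–Cerf [BC] and Ding–Fukushima–Sun–Xu [DFSX1, DFSX2] ($d\ge3$).

**Theorem A (Ball shape).** *For every $\epsilon>0$, with $\mu_N$-probability tending to one there is a point $y$ such that*
$$B(y;(1-\epsilon)\varrho_N)\cap\mathbb Z^d\subset S_{[0,N]}\subset B(y;(1+\epsilon)\varrho_N).$$

The fluctuation of the boundary is measured by
$$W_N=\inf\big\{r_2-r_1:\ B(y;r_1)\cap\mathbb Z^d\subset S_{[0,N]}\subset B(y;r_2)\text{ for some }y\in\mathbb R^d\big\}.$$
In [DFSX1] it is proved that $W_N\le\varrho_N^{\epsilon}$ for some $\epsilon\in(0,1)$, and the problem of finding the precise scale is posed. Our main result solves this problem for small $p$.

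**Theorem 1.1 (Boundary fluctuation).** *Let $d\ge2$. There exist $p_0,c,C>0$, depending only on $d$, such that for every $p\in(0,p_0]$,*
$$\lim_{N\to\infty}\mu_N\big(c(\log N)^2\le W_N\le C(\log N)^2\big)=1 .$$
*In the upper bound the two radii can be taken to be $\varrho_N\pm \frac C2(\log N)^2$.*

Let $\partial A$ be the set of sites outside $A$ that have a neighbor in $A$. The bound $|\partial S_{[0,N]}|\le\varrho_N^{d-1}(\log\varrho_N)^a$ was also obtained in [DFSX1]. Our proof removes the logarithm.

**Theorem 1.2 (Boundary size).** *Under the same assumptions,*
$$\lim_{N\to\infty}\mu_N\big(c\varrho_N^{d-1}\le|\partial S_{[0,N]}|\le C\varrho_N^{d-1}\big)=1.$$

**Remark 1.3.** The constant in the lower bound of Theorem 1.1 does not decay as $p\to0$. The deviation is a systematic dent rather than a random excursion. It occurs within distance $O(\varrho_N^{0.6})$ of each of the $2d$ points of the sphere at which the normal is a coordinate direction; see Proposition 2.3.

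**Remark 1.4.** We use that $p$ is small in order to make energy dominate entropy, and we prove nothing for $p>p_0$. For $d=2$ the restriction may be necessary, because the boundary then resembles the integer-valued Gaussian chain with $1/r^2$ interaction, which has a roughening transition [FZ].

Several ideas in the proof come from other problems. We treat the principal eigenfunction of the open cluster as an approximate minimizer of the Alt–Caffarelli functional [AC]; the regularity theory of that functional was applied to the Faber–Krahn inequality in [BDV]. Our Lipschitz and non-degeneracy arguments follow [AC]. The scheme of linearization followed by a barrier is due to De Silva [DS]; see [DSS, Fe] for almost minimizers. Feldman and Smart [FeS] found a different lattice effect, macroscopic facets, for local minimizers of a discrete version of the functional. Our lower bound uses Dobrushin's operation of erasing walls and shifting ceilings [Do], with multiscale contours in the spirit of Fröhlich–Spencer [FS] and Fröhlich–Zegarlinski [FZ]. The logarithmic energy of a step is familiar from dislocation models [GM].

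Throughout, $c$ and $C$ denote positive constants that depend only on $d$. We take $\beta$ large and then $N$ large, and we write
$$\varrho=\varrho_N,\qquad L=\log\varrho,\qquad K=\sqrt L\,\log L .$$
On the lattice, $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$ and $\partial_if(x)=f(x+e_i)-f(x)$. The increment along an edge $e$ is $\nabla_e f$, and $\mathcal E(f)=\sum_e(\nabla_ef)^2$. For smooth functions the same symbols denote the continuum operators, except in exact lattice identities. We write $x=(x',x_d)$. A *column* is a line parallel to $e_d$, and $e_d$ points *up*. Harnack's inequality, gradient estimates and Green function bounds for the random walk [LL] are used without comment. Appendix B is an index of notation.

## 2 Proof Outline

In this section we prove the only probabilistic estimate that is needed, and we reduce the theorems to two statements about an eigenfunction.

### 2.1 Environment Switching

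Let $\Omega$ be the open cluster of the origin. Under $\mu_N$ and given the range, the sites outside the range are independently open with probability $p$. As $p$ is small, with probability tending to one
$$\text{every site of $\Omega$ is within distance $CL$ of $S_{[0,N]}$.}\tag{2.1}$$
By Theorem A there is then a sequence $\epsilon_N\to0$ such that, with probability tending to one,
$$B(y;(1-\epsilon_N)\varrho)\cap\mathbb Z^d\subset\Omega\subset B(y;(1+\epsilon_N)\varrho)\quad\text{for some }y.\tag{2.2}$$

Let $\lambda$ be the principal Dirichlet eigenvalue of $-\Delta$ in $\Omega$. Let $u\ge0$ be its eigenfunction, extended by zero and normalized by $\|u\|_2^2=N/(2d\beta)$. This number is a dimensional constant times $\varrho^{d+2}$. On the event (2.2), domain monotonicity shows that $\lambda\varrho^2\to\lambda_*$ and that the second eigenvalue is at least $(1+c)\lambda$. The heat kernel bound at time $\varrho^2$ gives $\|u\|_\infty\le C\varrho$. Define
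$$\mathcal Q(w)=\mathcal E(w)-\lambda\|w\|_2^2,\qquad \mathcal F(w)=\mathcal Q(w)+|\{w>0\}|,\qquad \sigma=(\Delta+\lambda)u .$$
Then $\sigma\ge0$ is supported on $\partial\Omega$. Moreover $\mathcal Q(u)=0$, and $\mathcal Q(u,f)=-\langle\sigma,f\rangle$ for the associated bilinear form.

The next lemma is a form of the environment switching of [DFSX1] in which parts of the environment may be transported. A *move* consists of a set $V\subset\mathbb Z^d$, an injection $\pi:V\to\mathbb Z^d$, and a finite set $A\subset V^c$. It *applies* if $\Omega\setminus V=A$. We use finitely many families of moves. Their members are described by words of a fixed prefix-free binary code, so the description lengths $n$ satisfy $\sum2^{-n}\le1$. Put $\Box=[-5\varrho,5\varrho]^d\cap\mathbb Z^d$.

**Lemma 2.1 (Switching).** *With $\mu_N$-probability tending to one, (2.2) and the following hold. Suppose that a move of description length $n$ applies. Let $w\ge0$ be supported in $\Box$, vanish on $\pi(V\setminus\Omega)$, and satisfy $\kappa:=\|w\|_2^2/\|u\|_2^2\in[1/2,2]$. Put $\mathsf v=|\{w>0\}\setminus\pi(V)|-|A|$. Then*
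$$\mathcal Q(w)+\mathsf v\ \ge\ -\frac{C(n+L)}\beta-C|\mathsf v|\big(|\kappa-1|+\varrho^{-2}\big).\tag{2.3}$$

**Proof of Lemma 2.1.** Put $\theta(w)=(1-\mathcal E(w)/(2d\|w\|_2^2))^N$, and let $\theta(D)$ be its maximum over $w\ge0$ supported in $D$. By the spectral theorem,
$$\mathbf P(S_{[0,N]}\subset D)\le|D|^{1/2}\theta(D),\qquad \mathbb E[\theta(\Box\setminus\mathcal O)]\le|\Box|\,\mathbb P\otimes\mathbf P(\tau_{\mathcal O}>N).\tag{2.4}$$
For the second bound, note that $\theta(D)$ is at most the sum over $x\in D$ of the probabilities of staying in $D$ when started at $x$.

Fix a move. If it applies, then $A$ is open and $\Omega$ is the cluster of the origin in $(V\setminus\mathcal O)\cup A$. This cluster depends only on the configuration in $V$. Call that configuration *bad* if the cluster satisfies (2.2) and some $w$ as in the statement has $p^{\mathsf v}\theta(w)>2^n\varrho^{2d}\theta(\Omega)$. Choose one such $w$ for each bad configuration.

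Transport the configuration by $\pi$ and require the sites of $\{w>0\}\setminus\pi(V)$ to be open. Then the support of $w$ is open. Hence
$$\mathbb E[\theta(\Box\setminus\mathcal O)]\ge\mathbb E[p^{\mathsf v+|A|}\theta(w);\text{bad}]\ge2^n\varrho^{2d}p^{|A|}\,\mathbb E[\theta(\Omega);\text{bad}],$$
where $\Omega$ stands for the cluster just described. By (2.4), the $\mu_N$-probability that the move applies to a bad configuration is at most $|\Box|^{3/2}2^{-n}\varrho^{-2d}$. The sum of these bounds over all moves tends to zero.

Outside these events, $\log(\theta(u)/\theta(w))+\beta\mathsf v\ge-C(n+L)$. We may assume $\mathcal Q(w)\le|\Box|$, since (2.3) is otherwise trivial. The logarithm then equals $\beta\mathcal Q(w)\kappa^{-1}(1+O(\varrho^{-2}))$, and (2.3) follows. ∎

We call the last term of (2.3) the *normalization error*. If $w$ is positive on $\pi(V\cap\Omega)$, the left side of (2.3) equals $\mathcal F(w)-\mathcal F(u)$. This holds in particular for a *local move*, in which $V$ is the complement of a set $D$, $\pi$ is the identity, and $w=u$ on $V$. For a cube $D$, a local move can always be described with $|D|+CL$ bits.

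### 2.2 Reduction to the Principal Eigenfunction

Let $R=\sqrt{\lambda_*/\lambda}$. For $z\in\mathbb R^d$, let $U=U_z$ be the radial solution of $\Delta U+\lambda U=0$ that is positive in $B=B(z;R)$ and has $|\nabla U|=1$ on the sphere $\partial B$. We modify it outside $B(z;(1+c)R)$ so that it is radially decreasing. The Rellich identity $2\lambda\int_BU^2=d\,\mathrm{vol}(B)$ and the definition of $\varrho$ give
$$\int_BU^2=(R/\varrho)^{d+2}\|u\|_2^2.\tag{2.5}$$
We measure the distance from $u$ to $U$ through the condition
$$(U-h)_+\le u\le(U+h)_+\quad\text{on }\mathbb Z^d.\tag{H$_h$}$$
The following two propositions hold on the event of Lemma 2.1, and their proofs are deterministic.

**Proposition 2.2.** *There is a center $z$ for which $(\mathrm H_h)$ holds with $h=CL^2$. Moreover $|\partial\Omega|\le C\varrho^{d-1}$.*

**Proposition 2.3.** *For this $z$ there are $y_1,y_2\in\partial\Omega$, within distance $2\varrho^{0.6}$ of $z+Re_d$, such that $|y_2-z|-|y_1-z|\ge cL^2$.*

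Proposition 2.2 and (2.5) imply that $R=\varrho+O(L^2)$.

**Proof of Theorems 1.1 and 1.2.** We have $S_{[0,N]}\subset\Omega\subset B(z;\varrho+CL^2)$. For the inner ball, it suffices to show that the walk visits every $x$ with $u(x)\ge L^2$.

Let $\tilde u$ be a principal eigenfunction of $\Omega\setminus\{x\}$ with the same norm as $u$, and write $\tilde u=au+f$ with $f\perp u$. The spectral gap gives $\mathcal Q(\tilde u)=\mathcal Q(f)\ge c\,\mathcal E(f)$. If $a^2\le1/2$, then $\mathcal E(f)\ge c\varrho^d$. Otherwise $|f(x)|\ge L^2/2$, and $\mathcal E(f)\ge cL^3$ because the Green function of $\Box$ is at most $CL$. Thus $\theta(\Omega\setminus\{x\})\le e^{-cL^3}\theta(\Omega)$. Now (2.4) and a union bound over $x$ prove the upper bound in Theorem 1.1.

Suppose next that $y,r_1,r_2$ are as in the definition of $W_N$, with $r_2-r_1\le L^2$. The upper bound forces $|y-z|\le CL^2$. Therefore $|x-y|-|x-z|$ changes by $o(1)$ between $x=y_1$ and $x=y_2$. By (2.1), $r_1\le|x-y|\le r_2+CL$ on $\partial\Omega$. Proposition 2.3 gives $r_2-r_1\ge cL^2-CL$.

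The lower bound in Theorem 1.2 follows from Theorem A by projection onto a coordinate hyperplane. Given the range, the sites of $\partial S_{[0,N]}$ are independently obstacles with probability $1-p$. With high probability at least half of them therefore belong to $\partial\Omega$, and Proposition 2.2 gives the upper bound. ∎

### 2.3 Proof Outline for the Two Propositions

Local moves bound the energy of $u-U$ in a cube of side $r$ only up to an entropy term $r^{d-1}$, which is far too crude. We therefore also shift a set of columns of the environment by one unit. Such a move carries the microscopic disorder along and has a short description. It shows that $u-U$ satisfies a linear boundary condition up to an error $O(L)$ on each dyadic scale. Summing over scales gives Proposition 2.2.

For Proposition 2.3 we show that this error is really present and has a sign. At a distance $s$ from the top of the ball, with $s$ slightly larger than $\sqrt\varrho$, the sphere has slope $1/\ell$, where $\ell=\varrho/s$. The function $u+x_d$ is nearly harmonic in $\Omega$ and is *integer-valued* on $\partial\Omega$. A Peierls argument shows that the slope is realized by terraces separated by steps. A step has energy of order $\log\ell$ per unit $(d-2)$-volume, and it can be removed by lowering the columns that it encloses. Since this move cannot be profitable, the gain must be offset by a flux of $u-U$ of order $s^{d-2}L$. The average of $u-U$ thus drops by $cL$ from scale $2s$ to scale $s$, and this happens on $cL$ scales.

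**Organization of the paper.** Section 3 contains the estimates common to both bounds. Proposition 2.2 is proved in Section 4. In Section 5 we derive Proposition 2.3 from an estimate on terraces, which is proved in Section 6. Appendix A treats the linearized problem in the ball. From now on we work on the event of Lemma 2.1.

## 3 Estimates for the Principal Eigenfunction

### 3.1 Lipschitz estimate

**Lemma 3.1.** *There is $C_0$ such that $u(x)\le C_0(\operatorname{dist}(x,\Omega^c)+K)$. The function $(u-2C_0K)_+$ is $C$-Lipschitz.*

**Proof of Lemma 3.1.** Let $1\le r\le c\varrho$ and $t=r+\sqrt L$. Let $\zeta$ be a cutoff that equals one on $B(x;r)$ and is supported in $B(x;2r)$. Then $\mathcal Q(u+t\zeta)\le-2t\sigma(B(x;r))+Ct^2r^{d-2}$. By a local move this is at least $-C(r^d+L)$. Hence
$$\sigma(B(x;r))\le C(r+\sqrt L)r^{d-2}.$$
The Green function of a ball of radius $r$ at $(y,y')$ is at most $C\sum 2^{i(2-d)}$, summed over $i\ge 0$ with $|y-y'|\le2^i\le4r$. The Green potential of $\sigma$ in such a ball is therefore $O(r+K)$. That of $\lambda u$ is $O(r)$. So $u$ differs by $O(r+K)$ from a non-negative harmonic function in the ball.

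Harnack's inequality with $r=2\operatorname{dist}(x,\Omega^c)+2$ gives the first claim, which is trivial if this $r$ exceeds $c\varrho$. If $u(x)>2C_0K$, then $\operatorname{dist}(x,\Omega^c)>K$, and the interior gradient estimate gives $|\nabla u(x)|\le C$. ∎

By (2.2), (2.5) and the spectral gap, $\|u-(U_y)_+\|_2=o(\|u\|_2)$. Lemma 3.1 upgrades this to $\|u-(U_y)_+\|_\infty=o(\varrho)$. Together with (2.2), this shows that $(\mathrm H_{h_0})$ holds for a deterministic sequence $h_0=o(\varrho)$, which we may take larger than $\sqrt\varrho$. *In the rest of this section and in Section 4 we assume $(\mathrm H_h)$ with $L^2\le h\le h_0$.*

### 3.2 Excess energy

Let $\phi$ be a function on $\mathbb Z^d$, and order each edge $e=(x,y)$ so that $a_e=\phi(x)-\phi(y)\ge0$. The *excess* of $w\ge0$ on $e$ is
$$X^\phi_e(w)=\big(w(x)-w(y)-a_e1_{w(x)>0}\big)^2+2a_ew(y)1_{w(x)=0}\ \ge0 .$$
It equals $(\nabla_ew)^2-2\nabla_ew\,\nabla_e\phi+a_e^21_{w(x)>0}$. Writing $|\nabla^-\phi|^2(x)=\sum_{y\sim x}(\phi(x)-\phi(y))_+^2$, we obtain
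$$\mathcal F(w)=\sum_eX_e^\phi(w)+\sum_xV_x(w(x)),\qquad V_x(t)=(1-|\nabla^-\phi|^2(x))1_{t>0}-2t\Delta\phi(x)-\lambda t^2.\tag{3.1}$$

Suppose that $u-\phi_+$ has a constant strict sign on a finite set $A$ and does not have that sign on $\partial A$. Put $\xi=(u-\phi_+)1_A$. Then
$$\mathcal F(u)-\mathcal F(u-\xi)\ge\sum_e\big[X^\phi_e(\phi_++\xi)-X_e^\phi(\phi_+)\big]+\sum_{x\in A}\big[V_x(u(x))-V_x(\phi_+(x))\big].\tag{3.2}$$
Indeed, the right side is the change of $\mathcal F$ from $\phi_+$ to $\phi_++\xi$. The two sides differ by the sum of $-2(u-\phi_+)(x)(u-\phi_+)(y)\ge0$ over the edges $\{x,y\}$ leaving $A$.

**Lemma 3.2 (Counting).** *Let $Q$ be a cube of side $r$ in which $a_e\le2$ and $\partial_d\phi\le-c$. Put $X=\sum_{e\subset Q}X_e^\phi(u)$.*

1. *For $T\ge1$, at most $C(Tr^{d-1}+X)$ sites of $Q$ satisfy $0<u\le T$.*
2. *At most $C(r^{d-1}+X)$ edges of $Q$ join $\Omega$ to $\Omega^c$.*
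3. *Given $Q$, the set $\Omega\cap Q$ can be described with $C(r^{d-1}+X)$ bits.*

**Proof of Lemma 3.2.** Fix a column and move upward. If $x\in\Omega$, then either the edge above $x$ has excess at least $c$, or $u$ decreases along it by at least $c$. An edge along which $u$ increases by $t$ has excess at least $ct$. So the total increase of $u$ is at most $C$ times the excess of the column. The total decrease of $u\wedge T$ exceeds this by at most $T$, which gives the first claim. An edge from $x\in\Omega$ to $\Omega^c$ has $u(x)\le3$ or excess at least one, which gives the second.

Let $\mathsf k(x')$ be the height of the lowest site of the column that is not in $\Omega$, or the height just above $Q$ if there is none. Call the sites of $\Omega$ above it *floating*. Above $\mathsf k(x')$ the total decrease of $u$ is at most its total increase. Hence there are at most $C(r^{d-1}+X)$ floating sites. With the second claim, this gives the same bound for $\sum|\nabla\mathsf k|$.

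Describe $\mathsf k$ by its increments along a spanning tree, in unary. Then reveal the floating sites by exploring the connected set $\Omega$, starting from the sites below the graph of $\mathsf k$ and from the faces of $Q$. This uses one bit for each site examined. ∎

The lemma holds equally for any signed coordinate direction. It applies with $\phi=U$ to every cube of side at most $c\varrho$ that meets $\{|U|\le 2h\}$. Write $X(Q)=\sum_{e\subset Q}X_e^U(u)$.

**Lemma 3.3 (Excess bound).** *There is $C_1$ such that every cube $Q$ of side $r\in[C_1h,c\varrho]$ satisfies*
$$X(Q)\le C(r^{d-1}+h^2r^{d-2}).$$

**Proof of Lemma 3.3.** Let $\zeta$ be a smooth cutoff that equals one on $Q$ and is supported in the doubled cube $2Q$. Apply (3.2) with $\phi=U+h-2h\zeta$ and $A=\{u>\phi_+\}\subset2Q$.

On $Q$ we have $\phi_++\xi=u$. The excess of $\phi_+$ is bounded, and it vanishes except on edges crossing $\{\phi=0\}$. So the first sum in (3.2) is at least $X(Q)-Cr^{d-1}$.

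On $A$, both $u$ and $\phi_+$ equal $U+O(h)$, and $\Delta\phi+\lambda U=O(h/r^2)$. The indicator in $V_x$ changes at no more than $Chr^{d-1}$ sites, and $1-|\nabla^-\phi|^2=O(h/r)$ there. Hence the second sum is $O(h^2r^{d-2})$.

We bound the left side of (3.2) by a local move in $2Q$. If $2Q$ does not meet $\{|U|\le h\}$, then $n\le CL$ and $\mathsf v=0$. Otherwise we use Lemma 3.2, together with $|\mathsf v|\le Chr^{d-1}$ and $|\kappa-1|\le Chr^{d+1}\varrho^{-d-2}$. In both cases
$$X(Q)\le C(r^{d-1}+h^2r^{d-2})+C\beta^{-1}X(2Q).$$
Take the maximum over all cubes of side $r$. As $2Q$ is covered by boundedly many of them and $\beta$ is large, the last term can be absorbed. ∎

### 3.3 Shifting columns

Let $C_1h\le r\le c\varrho$. Fix a box with sides of order $r$ in which $\partial_dU\le-c$, whose bottom lies in $\{U>2h\}$ and whose top lies in $\{U<-2h\}$. Write $f^\pm(x)=f(x\pm e_d)$ and $v=u^+-u$. The *pressure* on a column of the box is
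$$P(x')=\sum_{x_d}(u\sigma^+-u^+\sigma)(x',x_d),$$
where the sum is taken inside the box.

**Lemma 3.4 (Shift inequality).** *Let $D$ be a set of columns of the box with description length $n$. Let $\chi$ take values in $[0,1]$ and be supported in the box. Suppose that $\chi(x)=1_D(x')$ at each site of the box where exactly one of $u,u^+$ vanishes. Then*
$$\sum_{x'\in D}(P(x')-1)+\sum_{e=\{x,y\}}v(x)v(y)(\nabla_e\chi)^2\ge-\frac{C(n+L)}\beta-Cr^{d-2}.\tag{3.3}$$
*If $u^+$ is replaced by $u^-$ in $v$ and in the hypothesis, then (3.3) holds with the sign of the first sum reversed.*

**Proof of Lemma 3.4.** In each column of $D$, delete the open site at the bottom of the box and lower all sites above it by one. The function $w=u+\chi v$ is allowed for this move, and $\mathsf v=-|D|$. Expanding $\mathcal Q$ gives
$$\mathcal Q(w)=-2\langle\chi v,\sigma\rangle-\langle\chi^2v,\sigma^+-\sigma\rangle+\sum v(x)v(y)(\nabla_e\chi)^2 .$$
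Since $u\sigma=0$, the first two terms add up to $\sum[\chi^2u\sigma^+-(2\chi-\chi^2)u^+\sigma]=\sum_DP$. In the box, $u\le Cr$, and $\sum|v|\le Cr^d$ by Lemma 3.3. So the normalization error is $O(r^{d-2})$.

For the second statement, raise the columns and insert one open site in each. Then $\mathsf v=|D|$, and the column sum of $u\sigma^--u^-\sigma$ is $-P$. ∎

We next construct a suitable $\chi$. Put $\delta(x)=(u(x)-2C_0K)_+\wedge r$, and regard $D$ as a union of unit cubes in $\mathbb R^{d-1}$. Let $\chi_D(x)$ be the average of $1_D$ over the cube of side $1+\delta(x)$ centered at $x'$. By Lemma 3.1, $\chi_D=1_D$ wherever one of $u,u^+,u^-$ vanishes. Also $|\nabla\chi_D|\le C/(1+\delta)$, and this gradient vanishes unless $\operatorname{dist}(x',\partial D)\le C(1+\delta)$.

Suppose that $D$ is chosen at random, so that each $x'$ has probability at most $Ct/r$ of being within distance $t\ge1$ of $\partial D$. Then $(\nabla\chi_D)^2$ has mean at most $C/(r(1+\delta))$. Moreover $v(x)^2\le C(1_\Omega(x)+X_e^U(u))$, where $e$ is the edge above $x$. Sum over dyadic values of $1+\delta$ using Lemmas 3.2 and 3.3. For every cube $Q$ of side $Cr$ that meets the sphere and on which $\partial_dU\le-c$, we get
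$$\text{mean of }\sum_{e\subset Q}|v(x)v(y)|(\nabla_e\chi_D)^2\le Cr^{d-2}\big(\log r+K+h^2/r\big).\tag{3.4}$$

Finally, for $f$ supported in the box, define
$$\mathcal T(f)=\sum_xf\cdot\big(u\sigma^+-u^+\sigma-1_\Omega+1_\Omega^+\big).$$
If $f(x)=\bar f(x')$ on $\{|U|\le2h\}$, then $\mathcal T(f)=\sum\bar f\,(P-1)$. The terms containing $\sigma$ add up to $\mathcal Q(u+u^+,fv)$. Write $f_{(i)}=\frac12(f+f(\cdot+e_i))$ and $\partial_d^-f=f-f^-$. The product rule and summation by parts give
$$\mathcal T(f)=\sum_x\sum_{i=1}^d\Big[v_{(i)}\,\partial_i(u+u^+)\,\partial_if-(\partial_iu)^2\,\partial_d^-f_{(i)}\Big]+\sum_x(\lambda u^2-1_\Omega)\,\partial_d^-f .\tag{3.5}$$
This is a lattice version of $\int\big[2\partial_du\,\nabla u-(|\nabla u|^2-\lambda u^2+1_\Omega)e_d\big]\cdot\nabla f$.

## 4 Proof of the Upper Bound

### 4.1 Proof of Proposition 2.2

We improve $(\mathrm H_h)$ first away from the sphere and then near it.

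**Lemma 4.1.** *There are constants $C_2,\Lambda$ with the following property. If $h\ge C_2L^2$, then there is $z'$ with $|z'-z|\le Ch$ such that $|u-U_{z'}|\le h/8$ on $\{U_{z'}\ge\Lambda h\}$.*

**Lemma 4.2.** *In the situation of Lemma 4.1, $(\mathrm H_{h/2})$ holds with center $z'$.*

**Proof of Proposition 2.2.** Start from $h_0$ and apply the two lemmas until $h<C_2L^2$; we may assume $C_2\ge2$. The bound on $|\partial\Omega|$ follows from Lemmas 3.2 and 3.3 with $r=c\varrho$. ∎

### 4.2 The linearized boundary condition

Call $F$ *admissible at scale $r$* if $F=f\partial_iU$ for some $i$, where:

- $f$ is supported in a ball of radius $r$ centered on $\partial B$, on which $|\partial_iU|\ge1/(2\sqrt d)$;
- $|\nabla^kf|\le r^{-k}$ for $0\le k\le d+3$;
- the normal derivative of $f$ vanishes on $\partial B$.

**Lemma 4.3.** *If $F$ is admissible at a scale $r\in[C_1h,c\varrho]$, then*
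$$\Big|\sum_{x\in B}(u-U)(\Delta+\lambda)F\Big|\le Cr^{d-2}\big(L+\sqrt h+h\sqrt{h/r}\big).\tag{4.1}$$

**Proof of Lemma 4.3.** By symmetry we may assume $i=d$ and $\partial_dU<0$. Take a box as in Section 3.3 that contains the support of $f$ with room to spare. Put $\Theta=\nabla u-1_\Omega\nabla U$, and let $1_\partial$ be the indicator of the sites within distance $3$ of $\partial\Omega$. By Lemmas 3.2 and 3.3,
$$\mathcal N:=\sum_{\rm box}(|\Theta|^2+1_\partial)\le Cr^{d-1}(1+h^2/r).$$

*Step 1: linearization of $\mathcal T(f)$.* In (3.5), replace each product $\partial_iu\,\partial_ju$ by
$$\partial_iU\,\partial_ju+\partial_jU\,\partial_iu-\partial_iU\,\partial_jU\,1_\Omega,$$
and replace $u^2$ by $2Uu-U^21_\Omega$. The total error is $O(r^{d-2}+h^2r^{d-3})$. Replacing differences of smooth functions by derivatives costs $O(r^{d-2})$. Summing the terms linear in $u$ by parts, we obtain
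$$\mathcal T(f)=-2\sum u\,(\Delta+\lambda)F-\sum_\Omega b+O(r^{d-2}+h^2r^{d-3}),$$
where $b=2\partial_dU\,\nabla U\cdot\nabla f+(1-|\nabla U|^2+\lambda U^2)\partial_df$.

The field $2\partial_dU\,\nabla U-(|\nabla U|^2-\lambda U^2+1)e_d$ is divergence free and tangent to $\partial B$. The same calculation in the continuum therefore gives $2\int_BU(\Delta+\lambda)F+\int_Bb=0$. These integrals differ from their lattice sums by $O(r^{d-2})$. Because the normal derivative of $f$ vanishes, $|b|\le Ch/r^2$ on $\Omega\triangle B$. Subtracting, we find
$$\mathcal T(f)=-2\sum_B(u-U)(\Delta+\lambda)F+O(r^{d-2}+h^2r^{d-3}).$$
It remains to bound $|\mathcal T(f)|$ by the right side of (4.1).

*Step 2: reduction to a function of $x'$.* Let $\bar f(x')$ be the value of $f$ where the column of $x'$ meets $\partial B$ inside the box. Put $f_1=(f-\bar f)\zeta(U/h)$ in the box, where $\zeta$ is a cutoff equal to one on $[-2,2]$. Then $\mathcal T(f)=\sum\bar f(P-1)+\mathcal T(f_1)$.

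The support of $f_1$ has at most $Chr^{d-1}$ sites. We have $|\nabla f_1|\le C/r$ and $|\nabla^2f_1|\le C/(rh)$, and the non-radial part of $\nabla f_1$ is $O(h/r^2)$. Replace $\nabla u$ by $1_\Omega\nabla U$ in (3.5). On the support of $f_1$, the radial component of the field in Step 1 is $O(h/\varrho)$. Hence
$$|\mathcal T(f_1)|\le C\Big(h^2r^{d-3}+r^{d-2}+\frac{\mathcal N+\sqrt{hr^{d-1}\mathcal N}}r\Big)\le Cr^{d-2}\big(\sqrt h+h\sqrt{h/r}\big).$$

*Step 3: the pressure.* We have $\bar f(x')=\sum_{a\le x'}\partial_1^-\cdots\partial_{d-1}^-\bar f(a)$, with the coordinatewise order, and the summand is $O(r^{1-d})$. Let $a$ be uniform in a cube of side $3r$ containing the support of the summand. Let $a'$ be uniform in a cube of side $r$ that lies beyond the first cube in every coordinate. Then $|\sum\bar f(P-1)|$ is at most $C$ times the mean of $|\sum_D(P-1)|$ for the random rectangle $D=[a,a')$.

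Apply both forms of Lemma 3.4 with $n=CL$, and with $\chi_D$ cut off vertically on scale $r$. By (3.4) the mean is at most $Cr^{d-2}(L+h^2/r)$. ∎

**Proof of Lemma 4.1.** Let $x_0\in B$ be a site at distance $t\ge\Lambda_0h$ from $\partial B$. Let $\varphi$ be a standard mollifier supported in $B(x_0;\epsilon t)$. Let $Y_1,\dots,Y_d$ be the functions $\partial_iU$, normalized in $L^2(B)$.

Lemma A.1 provides a solution of $(\Delta+\lambda)F=\varphi-\sum_i\langle\varphi,Y_i\rangle Y_i$, decomposed into admissible pieces and one interior piece. The interior piece contributes $O(1)$ to $\sum_B(u-U)(\Delta+\lambda)F$, because the lattice operator $\Delta+\lambda$ maps $u-U$ to $O(\varrho^{-3})$ on its support. Summing (4.1) over the other pieces gives
$$\Big|\sum_B(u-U)\varphi-\int\varphi\;a\cdot\nabla U\Big|\le C_\epsilon\big(L^2+L\sqrt h+h/\sqrt{\Lambda_0}\big).$$
Here $a\cdot\nabla U=\sum_iY_i\sum_B(u-U)Y_i$. The vector $a$ does not depend on $x_0$, and $|a|\le Ch$.

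The function $u-U-a\cdot\nabla U$ has gradient $O(h/t)$ near $x_0$. So the expression inside the absolute value differs from its value at $x_0$ by $O(\epsilon h)$. Choose $\epsilon$ small, and then $\Lambda_0$ and $C_2$ large. Since $U_{z-a}=U+a\cdot\nabla U+o(h)$, the lemma follows with $z'=z-a$ and $\Lambda$ large. ∎

### 4.3 Proof of Lemma 4.2

Write $U=U_{z'}$. Condition $(\mathrm H_{h'})$ holds for some $h'=Ch$, and we may assume $\Lambda h\ge2h'$.

*Step 1: barriers.* Fix $x_0$ with $U(x_0)=0$. Let $r=\Lambda'h$ and $\mathcal R=B(x_0;r)\cap\{|U|\le2\Lambda h\}$, and define
$$\varphi=\frac h4+h'\Big(\frac{2|x-x_0|^2}{r^2}-\frac Ur-\frac{4dU^2}{r^2}\Big).$$
Let $\Lambda'$ be a large constant. Then $\varphi\ge h/5$ in $\mathcal R$, $\varphi\ge h'$ near $|x-x_0|=r$, and $\varphi\le h/3$ in $\mathcal R\cap B(x_0;2\Lambda h)$. Since $r=o(\varrho)$, the functions $\phi=U\pm\varphi$ satisfy
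$$\pm\Delta\phi\le-h'/r^2,\qquad\pm(1-|\nabla^-\phi|^2)\ge0\qquad\text{in }\mathcal R.$$
By $(\mathrm H_{h'})$ and Lemma 4.1, the set $A=\{x\in\mathcal R:\pm(u-\phi_+)>0\}$ stays away from the boundary of $\mathcal R$. The right side of (3.2) is at least $h'r^{-2}\sum|\xi|-Cr^{d-1}$. By a local move the left side is at most $(C/\beta+o(1))r^d$. Thus $\sum|\xi|\le(C/\beta+o(1))h^{d+1}$.

By Lemma 3.1 and $K=o(h)$, it follows that $|\xi|\le\epsilon h$, where $\epsilon$ is as small as we wish if $\beta$ is large. Varying $x_0$, we obtain
$$(U-h/3)_+-\epsilon h\le u\le(U+h/3)_++\epsilon h\quad\text{on }\mathbb Z^d.$$
It now suffices to show that $u=0$ on $\{U\le-0.4h\}$.

*Step 2: non-degeneracy.* Suppose that $L\le r\le h$ and $u\le\epsilon_0r$ on $B(x;r)$, where $\epsilon_0$ is a small constant. Let $\zeta$ be a cutoff that vanishes on $B(x;r/2)$ and equals one outside $B(x;3r/4)$. Then
$$\mathcal Q(\zeta u)=\sum_{e=\{y,y'\}}u(y)u(y')(\nabla_e\zeta)^2\le C\epsilon_0^2r^d .$$
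A local move gives $|\Omega\cap B(x;r/2)|\le C(\epsilon_0^2+1/\beta)r^d$. Since $\Delta u\ge-\lambda u$, the mean value inequality yields $u(x)\le\frac12\max_{B(x;r)}u$.

We know that $u\le\epsilon h$ on $\{U\le-h/3\}$. Use the last estimate with $r=h/100,h/200,\dots$ until $r<2L$, and then $O(\log L)$ more times with the same radius. We find that $u\le\epsilon_0$ on $\{U\le-0.38h\}$.

If $\Omega$ met $\{U\le-0.4h\}$, it would contain a connected set $T$ of $\lceil L\rceil$ sites on which $u\le\epsilon_0$. Such a set has description length $CL$, and $\mathcal Q(u1_{T^c})=\mathcal Q(u1_T)\le2d\epsilon_0^2|T|$. This contradicts (2.3) for the local move in $T$, which has $\mathsf v=-|T|$. ∎

## 5 Proof of the Lower Bound

### 5.1 Proof of Proposition 2.3

From now on $h=CL^2$ and $z$ are as in Proposition 2.2. We move the origin to a lattice point nearest to $z+Re_d$, which adds $CL$ bits to each description. In this section $t=-x_d$ is the *depth* of $x$. Define
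$$\psi=u+x_d,\qquad\psi_0=\frac{(d-1)x_d^2-|x'|^2}{2\varrho},\qquad g=\psi-\psi_0 .$$
The polynomial $\psi_0$ is harmonic on the lattice. Taylor's formula gives $U=\psi_0-x_d+O(1)$ in $B(0;\varrho^{0.6})$. In this ball, therefore,
$$|g|\le Ch\ \text{ on }\Omega\cup\partial\Omega,\qquad\Delta g=-\lambda u\ \text{ in }\Omega,\qquad g=|x-z|-R+O(1)\ \text{ on }\partial\Omega.\tag{5.1}$$

Let $0<\epsilon_1\le1/100$ and $0<\epsilon\le\epsilon_1/10$, to be chosen later. For $s$ between $s_1=\varrho^{(1+\epsilon)/2}$ and $s_2=\varrho^{1/2+\epsilon}$, put
$$\ell=\varrho/s,\qquad J=s/\ell\in[\varrho^\epsilon,\varrho^{2\epsilon}],\qquad\Sigma=Js^{d-2}=s^{d-1}/\ell .$$
One should think of $J$ terraces of width $\ell$, whose steps have total size $\Sigma$. Every power of $L$ is $o(J)$, and $s^3\le\varrho^{1.51}$. Within distance $Cs$ of the origin, $\partial\Omega$ lies in $\{|x_d|\le CJ\}$. In that region we also have
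$$|\nabla\psi_0|\le C/\ell,\qquad|\nabla g|\le Ch/t\quad\text{for }t\ge\varrho^{\epsilon_1}/2.\tag{5.2}$$

Fix $\eta=1/100$. A site $x$ is *fractional* if $|x|\le5s$, $\varrho^{\epsilon_1}\le t<\ell$, and $\operatorname{dist}(\psi(x),\mathbb Z)>\eta$. Below, $|\nabla f(x)|^2$ is the sum of $(\nabla_ef)^2$ over the edges at $x$. The next proposition, proved in Section 6, says that the fractional sites occupy no more room and carry no more energy than they do for a regular staircase.

**Proposition 5.1 (Terraces).** *There is $C_*$, depending only on $d$, such that if $\beta$ is large enough in terms of $d$ and $\epsilon_1$, then for all $s\in[s_1,s_2]$,*
$$\sum_{x\text{ fractional}}\big(|\nabla\psi(x)|^2+t^{-2}\big)+\sum_{|x|\le5s,\ \ell\le t\le3\ell}|\nabla g(x)|^2\le C_*\Sigma L .$$

Fix a nonzero smooth function $\mathsf c:\mathbb R\to[0,1]$ supported in $[-2,-1/2]$. Let $\mathsf C$ be its primitive that vanishes at $-\infty$, and put $f^*(x)=\mathsf C(-|x|^2/2)$.

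**Lemma 5.2 (Flux).** *One can choose $\epsilon_1$ and $\epsilon$, depending only on $d$, so that for large $\beta$ and all $s\in[s_1,s_2]$,*
$$s^{-d}\sum_{t\ge\sqrt\varrho}g(x)\,(\Delta f^*)(x/s)\ge cL .$$

**Proof of Proposition 2.3.** Put $\varphi_s(x)=s^{-d}\mathsf c(-|x|^2/2s^2)$. Then $s\,\partial_s\varphi_s(x)=s^{-d}(\Delta f^*)(x/s)$. Integrating Lemma 5.2 against $ds/s$ gives
$$\sum_{t\ge\sqrt\varrho}g\,(\varphi_{s_2}-\varphi_{s_1})\ge cL^2 .$$
The two weights are non-negative, and their total masses equal the same constant up to $O(\varrho^{-\epsilon/2})$. So there are $x_1,x_2\in\Omega\cap B(0;2s_2)$ with $g(x_2)-g(x_1)\ge cL^2$.

A random walk started at $x_i$ hits $\partial\Omega$ before leaving $B(0;\varrho^{0.6})$, except with probability $O(s_2\varrho^{-0.6})$. This holds because $\Omega\subset\{x_d\le Ch\}$. The Green potential of $\lambda u$ in that ball is $o(1)$. By (5.1), $g(x_i)$ is within $O(1)$ of an average of $|y-z|-R$ over $y\in\partial\Omega\cap B(0;\varrho^{0.6})$. The proposition follows. ∎

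### 5.2 Proof of Lemma 5.2

For each integer $m\in[-2J,-J/2]$ we remove the step between the heights $m$ and $m+1$. We then add the resulting inequalities with weights $c_m=\mathsf c(m/J)$. Constants $c,C$ below do not depend on $\epsilon_1$ or $\epsilon$.

*Step 1: the profile of a step.* Let $\rho$ be a smooth even probability density supported in $[-1,1]$, and let $\Phi_0(y)=y_+\wedge1$. Define
$$\Phi(y,t)=\Phi_0\Big(\frac{y-2\eta}{1-4\eta}\Big)\ \ (t\le\ell),\qquad\Phi(y,t)=\int\Phi_0(y-at/\ell)\rho(a)\,da\ \ (t\ge2\ell),$$
and interpolate linearly in $t$ in between. With $\omega=1\vee(t/\ell)$,
$$0\le\partial_y\Phi\le1.05,\qquad\partial_y\Phi+\ell|\partial_t\Phi|\le C\omega^{-1}1_{|y|\le C\omega}.\tag{5.3}$$
Let $q=-|x|^2/2\varrho$. For $t\ge\varrho^{\epsilon_1}$ and $|x|\le5s$, put
$$f_m=\Phi(q+g-m,t).$$
This vanishes for $|x|\ge4s$, and we extend it by zero.

For $t<\ell$ we have $q+g=\psi-dt^2/2\varrho=\psi+o(1)$, and the increments of this function are $o(1)$ by (5.2). So at these depths, $0<f_m<1$ or $\nabla f_m\ne0$ can occur only at fractional sites, and for only one $m$. Also $|\nabla f_m|\le C(|\nabla\psi|+1/\ell)$.

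Each $f_m$ takes both values $0$ and $1$ on every line parallel to $e_1$ that has depth less than $\ell$ and passes within $s/10$ of the vertical axis. Summing over edges with $\varrho^{1/4}\le t<\ell$, we get $\sum_mc_m\sum_e|\nabla_ef_m|/t\ge c\Sigma L$. Proposition 5.1 gives $\sum_m\sum_et^{-2}1_{\nabla_ef_m\ne0}\le C\Sigma L$. By the Cauchy–Schwarz inequality there is $c_*=c_*(d)>0$ such that
$$\sum_mc_m\sum_{\varrho^{1/4}\le t<\ell}(\nabla_ef_m)^2\ge c_*\Sigma L.\tag{5.4}$$
This is the gain from removing the steps. We now show that the cost of cutting the environment is smaller.

*Step 2: a good scale for the cut.* Let $E(a,b)$ be the sum of $|\nabla\psi|^2+t^{-2}$ over the fractional sites with $a\le t\le b$. Fix a large integer $n_0$ and put $\epsilon_1=4^{-n_0-4}$. One of the $n_0$ numbers $a=\varrho^{4^i\epsilon_1}$, $1\le i\le n_0$, satisfies $E(a,a^4)\le C\Sigma L/n_0$. A second pigeonhole argument gives a power of two $r\in[a^2,a^3]$ such that, with $E=E(r/2,4r)$,
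$$E(\sqrt r,4r)+E\log r\le C\Sigma L/n_0 .\tag{5.5}$$
Note that $J^{10}\le r\le\varrho^{1/100}$, and that $E\le C\Sigma/\epsilon_1$.

Partition $\mathbb Z^{d-1}$ into cubes $I$ of side $r$. Let $I^*$ be the concentric cube of side $11r$, and put $\hat I=I\times\{r\le t\le2r\}$; define $\hat I^*$ likewise. Let $D_m$ be the union of the cubes $I$ such that $f_m$ has average at least $1/2$ over $\hat I$. Call $I$ *$m$-active* if $1_{D_m}$ is not constant on $I^*$. Put
$$b_m(I)=r^{-d}\sum_{\hat I^*}\big(r|\nabla f_m|+1_{0<f_m<1}\big),\qquad b(I)=\sum_mb_m(I).$$
By the $L^1$ Poincaré inequality, the mean distance on $\hat I^*$ from $f_m$ to one of the constants $0,1$ is at most $Cb_m(I)$. Hence
$$1_{I\text{ is $m$-active}}+r^{-d}\sum_{\hat I}|f_m-1_{D_m}|\le Cb_m(I),\qquad r^{d-2}\sum_I\big(b(I)+b(I)^2\big)\le CE.\tag{5.6}$$
The second bound follows from Step 1 and the Cauchy–Schwarz inequality.

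*Step 3: the shift.* Let $D_m'$ be the translate of $D_m$ by a random lattice vector $a$ with law proportional to $\prod_i\rho(a_i/r)$. Let $\bar f_m(x')$ be the probability that $x'\in D_m'$. Outside the $m$-active cubes, both $\bar f_m$ and $\chi_{D_m'}$ are locally constant and equal to $1_{D_m}$. Everywhere, $|\nabla^k\bar f_m|\le Cr^{-k}$ for $k\le2$.

Let $\zeta(t)$ increase smoothly from $0$ to $1$ between the depths $5r/4$ and $7r/4$. Put
$$\chi=(1-\zeta)\chi_{D'_m}+\zeta f_m,\qquad\hat f_m=(1-\zeta)\bar f_m+\zeta f_m .$$
Both functions can be cut off at no cost above height $r$, where $u=0$. Apply Lemma 3.4 to $D'_m$ and $\chi$ in a box of size $Cs$, and average over the translation. The first sum in (3.3) becomes $\mathcal T(\hat f_m)$.

By (3.4) and (5.6), the edges with $t\le2r$ contribute at most $CE\log r$ to the second sum, in total over $m$. On the deeper edges, $v=-1+o(1)$. The set $D'_m$ is described by the translation and by listing the $m$-active cubes with their status. The total description length is therefore at most $C(E+J)L$. With $\hat F=\sum c_m\hat f_m$, we get
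$$\mathcal T(\hat F)+1.01\sum_mc_m\sum_{t\ge2r}(\nabla_ef_m)^2\ge-C\Sigma L\Big(\frac1{n_0}+\frac1{\epsilon_1\beta}\Big).\tag{5.7}$$

*Step 4: linearization.* Now put $\Theta=\nabla u+1_\Omega e_d$, which equals $\nabla\psi$ in the interior of $\Omega$. Insert $v=\Theta_d-1_\Omega$ in (3.5), and recall that $\partial_d\hat F=0$ near $\partial\Omega$. The terms of order zero in $\Theta$ cancel in each column. The linear terms add up to $-\sum\Theta\cdot\nabla(\hat F+\hat F^-)$. By (5.1), $\sum\Theta\cdot\nabla(\hat F-\hat F^-)=\lambda\sum u\,\partial_d^-\hat F$. Thus
$$\mathcal T(\hat F)=-2\sum\Theta\cdot\nabla\hat F+O\Big(\sum|\nabla\hat F|\,\big(|\Theta|^2+1_\partial\big)+\lambda s^2\sum_\Omega|\partial_d\hat F|\Big),$$
where in the error term $\Theta$ may be evaluated at neighboring sites.

We bound the error in three ranges of depth.

- For $t\le r$, Lemmas 3.2 and 3.3 bound $\sum(|\Theta|^2+1_\partial)$ over each cube $I$ by $Cr^{d-1}$. By (5.6) the error is $O(E)$.
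- For $r\le t<\ell$, we have $|\Theta|\le Ch/t$ and $\sum|\nabla\hat F|/t\le C\Sigma L$. The error is $O((h^2/r+\lambda s^2\ell)\Sigma L)=o(\Sigma)$.
- For $t\ge\ell$, both $\Theta$ and $\nabla\hat F$ are $O(h/\ell)$. The error is $O(\Sigma h^3s^3/\varrho^2)=o(\Sigma)$.

Next we show that the depths $t\le2r$ contribute $O(E(\sqrt r,4r))$ to $\sum\Theta\cdot\nabla\hat F$. Write $F=\sum c_mf_m$ and $\bar F=\sum c_m\bar f_m$.

For $t\le\sqrt r$, sum by parts horizontally and use $|u-t_+|\le CJ$. The result is at most $CJ\sqrt r\sum_{x'}|\nabla^2\bar F|\le CE$.

For $\sqrt r<t\le2r$, let $\mathfrak s$ be a $1$-periodic Lipschitz function with $\mathfrak s(y)=y$ for $|y|\le2\eta$. Then $\nabla\psi=\nabla\mathfrak s(\psi)$ on edges with no fractional endpoint. In this layer $\sum(\nabla\hat F)^2\le CE$, by (5.6) and the $L^2$ Poincaré inequality for $F$. So replacing $\nabla\psi$ by $\nabla\mathfrak s(\psi)$ costs $O(E(\sqrt r,4r))$. Now decompose
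$$\nabla\hat F=\zeta\nabla F+\big[(1-\zeta)\nabla\bar F+(F-\bar F)\nabla\zeta\big],$$
with undifferentiated factors averaged over each edge. The first term is supported on fractional sites and contributes $O(E)$. The bracket has no vertical component at the ends of the layer, and by (5.6) its divergence has $\ell^1$ norm $O(E)$. As $\mathfrak s$ is bounded, it also contributes $O(E)$.

For $t\ge2r$ we may replace $\psi$ by $g$. Indeed $\psi_0$ is harmonic, and the boundary term at depth $2r$ is $O(s^{d-1}Jr/\varrho)=o(\Sigma)$. By (5.5), inequality (5.7) becomes
$$\sum_mc_m\sum_{t\ge2r}\big[-2\nabla_eg\,\nabla_ef_m+1.01(\nabla_ef_m)^2\big]\ge-C\Sigma L\Big(\frac1{n_0}+\frac1{\epsilon_1\beta}\Big).\tag{5.8}$$

*Step 5: extracting the flux.* On an edge $e=(x,y)$, write $\nabla_ef_m=a_m\nabla_eg+j_m$, where
$$j_m=\Phi\big(q(y)+g(x)-m,t(y)\big)-\Phi\big(q(x)+g(x)-m,t(x)\big)$$
and $0\le a_m\le1.05$. Then $1.51(\nabla_ef_m)^2\le2a_m(\nabla_eg)^2+Cj_m^2$. So the bracket in (5.8) is at most
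$$-\tfrac12(\nabla_ef_m)^2-2j_m\nabla_eg+Cj_m^2 .$$
By (5.3), $\sum_m\sum_ej_m^2\le Cs^{d-1}\sum_{t\le5s}\ell^{-2}\omega^{-1}\le C\epsilon\Sigma L$.

Choose $n_0$ large, then $\epsilon$ small, and then $\beta$ large. With $j=\sum c_mj_m$, (5.4) and (5.8) give
$$\sum_{t\ge2r}j\,\nabla_eg\le-\tfrac18c_*\Sigma L.\tag{5.9}$$
We have $|j|\le C/\ell$, and for $t<\ell$ it vanishes away from the fractional sites. By Proposition 5.1 and the Cauchy–Schwarz inequality, the depths $t\le2\ell$ contribute only $O(\Sigma\sqrt L)$ to (5.9).

The function $\sum_mc_m\Phi_0(y-m)$ has derivative $\mathsf c(y/J)+O(1/J)$. Since $|g|\le Ch$, it follows that for $t\ge2\ell$,
$$j=J\,\nabla_e\big[f^{**}(\cdot/s)\big]+O\Big(\frac h{J\ell}\Big),\qquad f^{**}(x)=\int\mathsf C(-|x|^2/2+ax_d)\rho(a)\,da .$$
By (5.2), the error contributes $O(\Sigma h^2L/J)=o(\Sigma)$ to (5.9).

Next, $f^{**}-f^*=O(x_d^2)$. Summing by parts onto $g$, we see that replacing $f^{**}$ by $f^*$ costs $O(Jh\ell s^{d-3}+J\lambda s^{d+1})=o(\Sigma)$. Therefore
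$$\sum_{t\ge2\ell}\nabla_eg\,\nabla_e[f^*(\cdot/s)]\le-cLs^{d-2}.$$
Finally, sum by parts onto $f^*$. The boundary term is $O(h\ell s^{d-3})$. Discarding the layer $t<\sqrt\varrho$ afterwards costs $O(h\sqrt\varrho\,s^{d-3})$. Both are $o(s^{d-2})$, and the lemma follows. ∎

## 6 Proof of the Terrace Estimate

In this section we prove Proposition 5.1. We erase the steps of the boundary, rebuild them as a regular staircase, and carry the small defects on the terraces to their new heights. Here $X_e$ is the excess with respect to $\phi=-x_d$, and columns are considered only above height $-40s$. The letter $t$ now denotes an approximate *value* of $u$.

### 6.1 The contour and its islands

A *point* is a pair $(x',t)\in\mathbb Z^{d-1}\times\{1,2,\dots\}$. Two points are *$*$-adjacent* if their $\ell^\infty$ distance is one. Put $\eta_t=\eta-t^2\varrho^{-1.1}$, which equals $\eta-o(1)$ for $t\le\ell$. A point $(x',t)$ is *regular with label $k\in\mathbb Z$* if:

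- $|u(x',k-t)-t|\le\eta_t$;
- in its column, $u<t-\frac12$ above the site $(x',k-t)$ and $u>t+\frac12$ below it;
- in the case $t=1$, $u=0$ above that site.

The label is unique. A point is *good* if it and all its $*$-neighbors are regular with the same label. Otherwise it is *bad*.

Let $\ell_0\in(\ell/8,\ell/4]$ be a power of two. Let $\mathbb S\subset\mathbb Z^{d-1}$ be a cube of side at most $30s$ that contains $\{|x'|\le10s\}$ and is a union of dyadic cubes of side $\ell_0$. Partition $\mathbb D=\mathbb S\times[1,2\ell_0)$ into *cells* $I\times[2^i,2^{i+1})$, where $I$ is a dyadic cube of side $2^i\le\ell_0$. Two cells are adjacent if they contain $*$-adjacent points. This graph has bounded degree. The *ancestors* of a cell are the cells whose base contains its base.

Our reference staircase is $b(x')=\lfloor-|x'|^2/2\varrho\rfloor$. A cell of side $2^i$ is a *seed* if $2^i=\ell_0$, or if its base is within $\ell^\infty$ distance $10\cdot2^i$ of $\partial\mathbb S$ or of a jump of $b$. The seeds form a connected set. At most $C\Sigma2^{-i(d-2)}$ of them have side $2^i$.

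For a set of points $A$, let $\operatorname{cap}(A)$ be the least Dirichlet energy of a function on the half-lattice that equals one on $A$ and zero at $t=0$. A cell of side $2^i$ has capacity at most $C2^{i(d-2)}$. Hence
$$\text{the number of seeds and the capacity of their union are at most }C\Sigma L.\tag{6.1}$$

Let $\mathcal B$ be the set of cells that contain a bad point, and let $M$ be large. Among the connected sets of cells that contain all seeds, choose $\Gamma$ to maximize
$$M|\Gamma\cap\mathcal B|-|\Gamma| .$$
Comparison with the set of seeds gives
$$|\Gamma|\le M|\Gamma\cap\mathcal B|+C\Sigma L.\tag{6.2}$$
By maximality, no cell of $\mathcal B\setminus\Gamma$ is adjacent to $\Gamma$. The *contour* $\gamma$ consists of all points of the seeds and all bad points in cells of $\Gamma$.

Consider a $*$-connected component of bad points of $\mathbb D$ that is not in $\gamma$. Add to it all components of its complement in $\mathbb D$, except the one containing the cells of $\Gamma$. We call the result an *island*. No island touches a cell of $\Gamma$.

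We use the following fact [T]. If a subset of a box in $\mathbb Z^d$ is $*$-connected, then the points $*$-adjacent to it in any one component of its complement form a connected set. The points surrounding an island are good, so they have a common label. We give this label to all points of the island, keeping only the islands that are maximal under inclusion. Let $\mathcal I$ be their union.

**Lemma 6.1 (Islands are sparse).** *Let $\delta>0$, and let $M$ be large in terms of $d,\delta,\epsilon_1$. Then $\mathcal I\subset\{t<\varrho^{\epsilon_1}/2\}$. A random walk started in $\gamma$ and killed at $t=0$ hits $\mathcal I$ with probability at most $\delta$.*

Let $\mathcal G_0=\mathbb D\setminus(\gamma\cup\mathcal I)$; its points are good. The *erased columns* are $\mathcal K=\{x':(x',1)\in\gamma\}$. Put
$$\mathcal G=\mathcal G_0\cup\mathcal I\cup\{(x',t):x'\in\mathbb S\setminus\mathcal K,\ t\le0\},$$
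where $(x',t)$ with $t\le0$ receives the label of $(x',1)$. The label $k$ is locally constant on $\mathcal G$. For $y=(x',t)$ that lies in $\mathcal G$ or is regular, define
$$\iota(y)=(x',k-t),\qquad\xi(y)=u(\iota(y))-t_+ .$$

In each column, $\mathcal G$ is a union of intervals $[t_1,t_2]$ whose finite endpoints are good. By regularity of the endpoints, $\iota$ maps such an interval bijectively onto the sites of the column with $t_1-\frac12\le u\le t_2+\frac12$. A point of $\gamma$ adjacent to $\mathcal G$ is regular, with the same label as its neighbor. It follows that $\iota$ maps the edges meeting $\mathcal G$ injectively to edges of $\mathbb Z^d$. We call the images *carried*. All other edges that meet the cylinder $\mathbb S\times[-20s,\infty)$ are called *erased*.

Let $\mathcal E_0$ be the Dirichlet form over the edges that meet $\mathcal G_0$. On the image of such an edge, $X_e(u)=(\nabla\xi)^2$, and $|\xi|\le\eta$ at both endpoints.

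Let $\xi'$ equal $\xi$ on $\mathcal G\setminus\mathcal G_0$, vanish on $\gamma$, and be harmonic on $\mathcal G_0$. Put $\xi_1=\xi-\xi'$.

Set $Y_e(w)=(\nabla_e(w+x_d-\psi_0))^2$ if both endpoints of $e$ have $x_d\le-\ell$, and $Y_e(w)=X_e(w)$ otherwise. The energy that we stand to gain is
$$G=\sum_{e\text{ erased}}Y_e(u)+\mathcal E_0(\xi_1).$$

**Lemma 6.2 (Capacity).** *We have $\operatorname{cap}(\gamma)\le C(G+\Sigma L)$.*

**Lemma 6.3 (Entropy).** *The set $\mathcal K$, the intersection of $\Omega$ with the erased columns, and the labels $k(x',1)$ of the other columns can be described with $CM(G+\Sigma L)$ bits.*

The constants $C$ in this section do not depend on $M$ or $\epsilon_1$. We first deduce the proposition from these three lemmas.

### 6.2 Proof of Proposition 5.1

*The staircase.* Put $\mathsf d(x)=1+(\psi_0(x',0)-x_d)_+$. For $x_d\ge-\ell$, let $b^*(x)$ be the average of $b$ over the cube of side $\mathsf d(x)$ centered at $x'$. For $x_d\le-2\ell$, let $b^*=\psi_0$. In between, interpolate these two expressions linearly.

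Choose $\vartheta$ with values in $[0,1]$ such that $|\nabla\vartheta|\le C/\mathsf d$ and $\vartheta=1$ exactly outside the cylinder. We also require $\vartheta=0$ in the cylinder wherever $x_d\ge-10s$ and $\operatorname{dist}(x',\partial\mathbb S)\ge2+\mathsf d/20$. Define
$$w_0=(1-\vartheta)(b^*-x_d)_++\vartheta u .$$
For $x_d\ge-\ell$ we have $|\nabla b^*|\le C/\mathsf d$, and $\nabla b^*=0$ unless $x'$ is within $C\mathsf d$ of a jump of $b$. These edges contribute $O(\Sigma L)$ to $\sum Y_e(w_0)$. The interpolation layer contributes $O(\Sigma)$. By (5.1) and the gradient estimate, the part of the cylinder where $\vartheta>0$ contributes in addition $O(h^4s^{d-2})=o(\Sigma)$. Thus $\sum Y_e(w_0)\le C\Sigma L$, where sums of $Y_e$ run over the edges that meet the cylinder.

*The move.* If $(x',t)$ is in $\mathcal G$ or adjacent to it, then $b$ is constant near $x'$ and $w_0(x',b(x')-t)=t_+$. Define
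$$w(x',b(x')-t)=t_++\xi'(x',t)\quad\text{for }(x',t)\in\mathcal G,$$
and put $w=w_0$ elsewhere. The labels are within $Ch$ of $b$ by (5.1), so $|w-u|\le Ch$.

Let $V$ consist of two parts. The first is the complement of $\mathbb S\times[-30s,\infty)$, on which $\pi$ is the identity. The second consists of the sites above height $k(x',1)-25s$ in each column $x'\in\mathbb S\setminus\mathcal K$, which $\pi$ shifts by $b(x')-k(x',1)$.

In such a column, all sites outside $\Omega$ lie in the image of the topmost interval of $\mathcal G$. Hence $w$ vanishes on $\pi(V\setminus\Omega)$ and is positive on $\pi(V\cap\Omega)$. The normalization error is $O(s^{d-2})$. Lemmas 2.1 and 6.3 give
$$\mathcal F(u)-\mathcal F(w)\le CM\beta^{-1}(G+\Sigma L)+\Sigma.\tag{6.3}$$

*The gain.* By (3.1), $\mathcal F(u)-\mathcal F(w)=\sum(X_e(u)-X_e(w))+O(s^{d-2})$. Since $\psi_0$ is harmonic, replacing $X_e$ by $Y_e$ produces only a boundary term at height $-\ell$, of size $O(hs^{d-2})$. The carried edges that do not come from edges meeting $\mathcal G_0$ have the same excess before and after the move. Therefore
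$$\mathcal F(u)-\mathcal F(w)\ge G+2\mathcal E_0(\xi',\xi_1)-C\Sigma L.\tag{6.4}$$

The function $\xi'$ is harmonic on $\mathcal G_0$, and on the boundary of $\mathcal G_0$ the function $\xi_1$ is nonzero only at points of $\gamma$. Hence
$$|\mathcal E_0(\xi',\xi_1)|\le C\sum_{y\in\gamma}\mathbf P_y(\text{the killed walk reaches $\mathcal I$ before returning to }\gamma).$$
Start the killed walk from the equilibrium measure of $\gamma$, which has mass $\operatorname{cap}(\gamma)/2d$. Each point of $\gamma$ is then visited once in expectation. So the last sum is the expected number of passages from $\gamma$ to $\mathcal I$. By Lemma 6.1 it is at most $\operatorname{cap}(\gamma)\sum_{n\ge1}\delta^n$.

Choose $\delta$ small in terms of $d$, then $M$ as in Lemma 6.1, and then $\beta$ large. Combining (6.3), (6.4) and Lemma 6.2, we obtain
$$G+\operatorname{cap}(\gamma)\le C\Sigma L,$$
where $C$ depends only on $d$.

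*Conclusion.* No island reaches the depths considered in Proposition 5.1. So all edges at fractional sites are erased, as are all edges in the second sum of the proposition. On each of them, $(\nabla_e\psi)^2$ and $(\nabla_eg)^2$ are at most $2Y_e(u)+C\ell^{-2}$. This bounds the two energy terms.

The fractional sites with $u\ge\ell_0$ contribute $O(\Sigma)$ to $\sum x_d^{-2}$. To any other fractional site $x$ we assign the point $(x',t)$, where $t$ is an integer nearest to $u(x)$. This point is not regular, so it lies in $\gamma$. We have $t\asymp|x_d|$, and the assignment is at most two-to-one by (5.2). Hardy's inequality in the variable $t$, applied to the equilibrium potential of $\gamma$, gives $\sum_\gamma t^{-2}\le4\operatorname{cap}(\gamma)$. ∎

### 6.3 Proofs of the contour estimates

**Proof of Lemma 6.1.** We first show that the component of bad points defining an island contains a point with $t=1$. Suppose that it does not. Then in each column the island lies between good points with its label $k$, so $\iota$ maps it into $\Omega$. There $0\le-\Delta\xi=\lambda u\le\varrho^{-1.4}$, and the functions $\eta_t\pm\xi$ are superharmonic. By the maximum principle, $|\xi|\le\eta_t$ on the island. All its points are then regular with label $k$, and hence good. This is a contradiction.

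It follows that a component of $\mathcal B\setminus\Gamma$ that contains a cell of side $2^i$ has at least $i+1$ cells. Any component can be joined to the seeds by $CL$ ancestors. By maximality of $\Gamma$, we get $(M-1)(i+1)\le CL$, which proves the first claim.

Now let $y\in\gamma$ lie in a cell $Q$ of side $t$. Fix a large integer $\alpha$, and put $r_i=2^{\alpha(i+1)}$. For dyadic $r\ge t\vee2^i$, let $n(i,r)$ be the number of cells of $\mathcal B\setminus\Gamma$ of side $2^i$ within horizontal distance $r$ of $Q$.

Add to $\Gamma$ the components that contain these cells. For each component, also add the ancestors of one such cell up to side $r_i$, stopping earlier if a seed is reached. This uses at most $C\alpha$ connecting cells for each added cell of $\mathcal B$.

- If $r<r_i$, the ancestors of $Q$ up to side $r_i$ and $O(1)$ further cells complete the connection, within the same budget.
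- If $r\ge r_i$, we complete it with the ancestors of $Q$ up to side $r$, and with all cells of side between $r_i$ and $r$ within distance $Cr$.

For $M\ge C\alpha$, maximality of $\Gamma$ therefore gives
$$n(i,r)\le C\big((r/r_i)^{d-1}+\log(2r/t)\big)1_{r\ge r_i}.$$

By the Green function bound in a half-space, the walk from $y$ hits a cell of side $2^i$ with probability at most $Ct\,2^{i(d-1)}r^{-d}$. Here $r$ is comparable to the largest of $t$, $2^i$, and the horizontal distance to the cell. To enter an island the walk must hit a bad point of it. So the probability of hitting $\mathcal I$ is at most
$$C\sum_{i\ge0}\ \sum_{r\ge t\vee r_i}\frac tr\Big(\frac{2^i}{r_i}\Big)^{d-1}\log\frac{2r}t\le C2^{-\alpha},$$
where $r$ runs over powers of two. ∎

**Proof of Lemma 6.2.** Call a point $(x',t)\in\gamma$ *defective* if it is not regular although its column contains a site with $|u-t|\le\eta_t$. Take the site nearest to that one at which the second condition of regularity fails. If only the third condition fails, take the top site of $\Omega$ in the column. At the chosen site there is a vertical edge $e$ such that
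$$X_e(u)\ge\max\{1/5,\ c|\nabla_eu|\},$$
and the interval between the two values of $u$ on $e$ is within distance one of $t$.

This edge is erased. Indeed, edges meeting $\mathcal G_0$ have excess at most $4\eta^2$. Also, every positive integer within distance one of the values on a vertical island edge gives a point of $\mathcal G$ in that column. Hence there are at most $CG$ defective points.

Define a function $\mathfrak f$ on $\mathbb D$ as follows:

- $\mathfrak f=|\xi_1|\wedge\frac\eta2$ on $\mathcal G_0$, and $\mathfrak f=0$ on $\mathcal I$ and at $t=0$;
- $\mathfrak f=|\xi|\wedge\frac\eta2$ at regular points of $\gamma$;
- $\mathfrak f=\frac\eta2$ at the other points of $\gamma$.

We claim that its Dirichlet energy is at most $CG$. The edges meeting $\mathcal G_0$ contribute at most $\mathcal E_0(\xi_1)$, and those meeting a defective point contribute at most $CG$.

Consider any other edge $\{y,y'\}$ in $\gamma$ along which $\mathfrak f$ changes. One endpoint, say $y$, is regular. Let $e$ be the corresponding edge at $\iota(y)$; it is erased. If the value of $u$ at the far end of $e$ is within $\eta_{t'}$ of the coordinate $t'$ of $y'$, then $y'$ is regular with the same label as $y$. Otherwise, either $y'$ is not regular, or it has a different label and $X_e(u)\ge1/5$. In every case $|\mathfrak f(y)-\mathfrak f(y')|^2\le CX_e(u)$.

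The edge from a non-defective point $(x',1)\in\gamma$ to $t=0$ is handled in the same way, using the erased edge above the top site of $\Omega$ in that column. Each erased edge is used a bounded number of times, and the claim follows.

The same argument shows that $\gamma$ contains at most $CG$ pairs of adjacent regular points with different labels. Raise $\mathfrak f$ to $\eta/2$ at these points. Now every point of $\gamma$ outside the seeds is equal or $*$-adjacent to a point at which $\mathfrak f=\eta/2$. Replace $\mathfrak f$ on $\{t\ge1\}$ by its maximum over $*$-neighborhoods, which multiplies the energy by at most $C$. Multiply the result by $2/\eta$, and take its maximum with the equilibrium potential of the seeds. This function equals one on $\gamma$, and by (6.1) its energy is at most $C(G+\Sigma L)$. ∎

**Proof of Lemma 6.3.** Let $\mathfrak p$ be the equilibrium potential of $\gamma$. For each cell of $\Gamma\cap\mathcal B$ that is not a seed, the sum of $|\nabla\mathfrak p|^2+\mathfrak p^2/t^2$ over the cell and its neighbors is at least $c$. For $d\ge3$ this holds because a single point has positive capacity. For $d=2$, the first paragraph of the proof of Lemma 6.1 shows that each component of bad points reaches $t=1$ or a seed. So $\gamma$ contains a $*$-path from the cell whose diameter is comparable to its side $2^i$. This path meets $c2^i$ parallel lines, each of which contributes $c2^{-i}$.

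By Hardy's inequality, (6.1), (6.2) and Lemma 6.2, it follows that
$$|\Gamma|\le CM(G+\Sigma L).$$
The set $\Gamma$ is connected in a graph of bounded degree, so it can be described with $C(|\Gamma|+L)$ bits. The same is true of $\mathcal K$, which corresponds to a subset of the cells of $\Gamma$ of side one.

For $x'\in\mathcal K$, let $\mathsf k(x')$ be the height of the lowest site outside $\Omega$. For $x'\notin\mathcal K$, put $\mathsf k(x')=k(x',1)$. Suppose that an erased column is adjacent to a column of $\mathbb S\setminus\mathcal K$. Then the points with $t=1$ in both columns are regular with the same label. In particular, neither column has floating sites. So $\mathsf k$ changes only across edges inside $\mathcal K$.

In an erased column, all floating sites and all sites with $u\le1$ lie above $\iota(\mathcal G)$. The vertical edges in this top part are erased. So are the edges that join $\Omega$ to $\Omega^c$ between two erased columns, and such an edge has excess at least one unless $u\le1$ on it. The proof of Lemma 3.2, applied to these top parts, bounds both $\sum|\nabla\mathsf k|$ and the number of floating sites in erased columns by $C(|\mathcal K|+G)$.

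We describe the columns along $\partial\mathbb S$ in full, which takes $Chs^{d-2}\le\Sigma$ bits. We describe $\mathsf k$ by one value and its increments inside $\mathcal K$. Finally, we reveal the floating sites by exploring $\Omega$ inside the erased columns, as in Lemma 3.2. ∎

## Appendix A. The linearized problem in the ball

**Lemma A.1.** *Let $x_0\in B$, $t=\operatorname{dist}(x_0,\partial B)$ and $\epsilon\in(0,1/4)$. Let $\varphi$ be a standard mollifier supported in $B(x_0;\epsilon t)$. The equation $(\Delta+\lambda)F=\varphi-\sum_i\langle\varphi,Y_i\rangle Y_i$ has a solution in $B$ of the form*
$$F=\varrho^{2-d}F_0+\sum_rr^{2-d}F_r .$$
*Here $r$ runs over dyadic scales between $t\wedge c\varrho$ and $c\varrho$, and each $F_r$ is a sum of at most $C_\epsilon$ functions admissible at scale $r$. The function $F_0$ is supported in $\{U\ge c'\varrho\}$ for a constant $c'>0$, and $|\nabla^kF_0|\le C_\epsilon\varrho^{-k}$ for $k\le4$.*

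**Proof of Lemma A.1.** Impose the Robin condition $\partial_\nu F+\frac{d-1}RF=0$ on $\partial B$, where $\nu$ is the outer normal. The functions $\partial_iU$ satisfy this condition and are annihilated by $\Delta+\lambda$.

They span the kernel. To see this, expand a solution of the homogeneous equation in spherical harmonics. The solution of degree zero is $U$, which violates the boundary condition. In degree $l\ge1$ the radial factor is positive on $(0,R]$. Its logarithmic derivative at $R$ is strictly increasing in $l$, by Sturm comparison. So only $l=1$ occurs.

By the Fredholm alternative there is a solution $F$ orthogonal to the kernel. The generalized Green function of this smooth elliptic boundary value problem satisfies the classical bounds $|\nabla_x^kG(x,y)|\le C_k|x-y|^{2-d-k}$ for $k\ge1$; see [Kr]. The bound also holds for $k=0$, with an additional factor $\log(4R/|x-y|)$ when $d=2$. With interior estimates near $x_0$, this gives the same bounds for $\nabla^kF$, with $t+|x-x_0|$ in place of $|x-y|$ and constants depending on $\epsilon$.

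Split $F$ by a partition of unity on scale $c\varrho$ whose members have zero normal derivative on $\partial B$. The interior pieces form $F_0$. Write each boundary piece as $f\partial_iU$, with $|\partial_iU|\ge1/(2\sqrt d)$ near its support. Then $\partial_\nu f=0$, and
$$|\nabla^kf|\le C_\epsilon(t+|x-x_0|)^{2-d-k}\qquad(1\le k\le d+3).$$
Extend $f$ across $\partial B$ with the same bounds.

If $t\ge c\varrho$, or if the support of $f$ is far from $x_0$, the piece already has the required form. Otherwise, let $\bar x_0$ be the point of $\partial B$ nearest to $x_0$. Let $\zeta_r$ be a cutoff on scale $r$ around $\bar x_0$ with $\partial_\nu\zeta_r=0$. Let $a_r$ be a value of $f$ at distance $r$ from $\bar x_0$, and put $f_r=f+\zeta_r(a_r-f)$. Then $f$ is the sum of $f-f_t$, the differences $f_r-f_{2r}$, and a last term on scale $c\varrho$. After multiplication by $\partial_iU$, each summand is $O_\epsilon(r^{2-d})$ times a function admissible at a scale comparable to $r$. ∎

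## Appendix B. Index of notation

| Symbol | Defined in |
|---|---|
| $\mu_N,\ \beta,\ \varrho,\ W_N,\ L,\ K,\ \mathcal E$ | Section 1 |
| $\Omega,\ \lambda,\ u,\ \sigma,\ \mathcal Q,\ \mathcal F$, moves | Section 2.1 |
| $R,\ B,\ U,\ (\mathrm H_h)$ | Section 2.2 |
| $X_e^\phi,\ X(Q)$, floating sites | Section 3.2 |
| $v,\ P,\ \chi_D,\ \mathcal T$ | Section 3.3 |
| $\psi,\ \psi_0,\ g,\ s,\ \ell,\ J,\ \Sigma,\ \eta$ | Section 5.1 |
| $\Gamma,\ \gamma,\ \mathcal I,\ \mathcal G,\ \mathcal K,\ \iota,\ Y_e,\ G$ | Section 6.1 |
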